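\documentclass[11pt]{article}
\usepackage{a4}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mquestion}{Motivating question}
\newtheorem*{thmA}{Theorem \ref{main}}
\newtheorem*{thmB}{Theorem \ref{monolith}}
\newtheorem*{thmC}{Theorem \ref{chain}}
\newtheorem*{thmD}{Theorem \ref{maxn}}
\newtheorem*{thmE}{Theorem \ref{CB}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\F}{\mathbb{F}_{2}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathfrak{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\qm}{\mathord{?}}
\newcommand{\dg}{\mathord{\dagger}}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\GL}{GL}

\title{\textbf{Finding finitely presented groups\\with prescribed normal subgroups}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
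\maketitle

\begin{abstract}
We construct finitely presented groups whose entire lattice of normal subgroups is prescribed. From any finitely generated, recursively presented module over a free $\F$-algebra we compute a finitely presented group whose normal subgroups correspond exactly to the submodules, apart from two more at the top. It follows that no algorithm finds a non-trivial element, of any length, in the monolith of a monolithic group, and that there is a finitely presented group with unsolvable word problem whose normal subgroups form a chain satisfying the maximal condition. We also show that the maximal and minimal conditions on normal subgroups are $\Pi^{1}_{1}$-complete properties of finite presentations, and that the Cantor--Bendixson rank of the space of marked groups on $m\geq 2$ generators is exactly the Church--Kleene ordinal $\omega_{1}^{CK}$.
\end{abstract}

\section{Introduction}

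A finitely presented simple group has solvable word problem, by an argument of Kuznetsov. Fix a non-trivial element $s$. Given a word $w$, search simultaneously for a proof that $w=1$, and for a proof that $s=1$ follows from the extra relation $w=1$. The same argument applies to a \emph{monolithic} group, that is, a group with a smallest non-trivial normal subgroup (its \emph{monolith}), provided that $s$ is taken from the monolith. See \cite{CGP} for a general treatment.

This argument led Chiodo \cite{Chi} to ask whether a non-trivial element can be computed from a finite presentation of an arbitrary non-trivial group. He proved that it cannot if the length of the output is bounded in advance. He also observed that the problem would be solvable if every finitely generated perfect group were the normal closure of one element, which Chen and Lodha \cite{CL} have since shown to be false.

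The bound on the length reflects a general weakness of the classical constructions. Those of Boone, Higman, Adian and Rabin control a chosen set of words, but they add generators, and they say little about the normal closure of an arbitrary word in the enlarged group. Kharlampovich's soluble groups \cite{Khar} encode a computation in one normal subgroup, but have many others. At the opposite extreme, the recently announced proof of the Boone--Higman conjecture \cite{OAI} gives a large supply of finitely presented groups with only two normal subgroups. We are interested in what lies between.

\begin{mquestion}
Can the whole lattice of normal subgroups of a finitely presented group be prescribed by a recursive enumeration?
\end{mquestion}

We show that it can, in considerable generality. Let $A=\F\langle t_{0},t_{1},\ldots\rangle$ be the free algebra of countable rank over the field with two elements. By a \emph{recursively presented module} we mean a right $A$-module given by finitely many generators and a recursively enumerable set of relations. The submodule lattices of these modules include the ideal lattices of all recursively presented unital $\F$-algebras. Here is our main result, in short form.

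\begin{thmA}
There is a recursive procedure that, given a recursively presented module $N$, outputs a finite presentation of a group $G_{N}$ with normal subgroups $B_{0}<B<G_{N}$ such that every normal subgroup other than $B$ and $G_{N}$ lies in $B_{0}$, and the lattice of those lying in $B_{0}$ is isomorphic to the lattice of submodules of $N$.
\end{thmA}

The subgroup $B$ is an elementary abelian $2$-group. The hypothesis on $N$ is thus the natural one: in any finitely presented group, an elementary abelian $2$-subgroup which is the normal closure of a finite set is a recursively presented module.

We do not settle Chiodo's question, since every $G_{N}$ maps onto one fixed simple group. We do settle, with no bound on length, the problem of finding the element $s$ that Kuznetsov's argument needs. We also show that his theorem fails as soon as an infinite descending chain of normal subgroups is allowed.

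\begin{thmB}
No algorithm, given a finite presentation of a monolithic group, outputs a non-trivial element of the monolith. This holds even for groups with at most four normal subgroups, and the word problem is not uniformly solvable for these groups.
\end{thmB}

\begin{thmC}
There is a finitely presented group with unsolvable word problem whose non-trivial normal subgroups form a single descending sequence. All of its proper quotients have solvable word problem.
\end{thmC}

The familiar undecidable properties of finite presentations are arithmetical. For example, having solvable word problem is $\Sigma^{0}_{3}$-complete \cite{BR}. The chain conditions on normal subgroups turn out to be much harder. Wesolek and Williams \cite{WW} proved the related fact that the maximal condition is not Borel in the space of all countable marked groups.

\begin{thmD}
The set of finite presentations of groups satisfying the maximal condition on normal subgroups is $\Pi^{1}_{1}$-complete. The same is true for the minimal condition.
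\end{thmD}

Our last application concerns the space $\mathcal{G}_{m}$ of marked groups on $m$ generators. The problem of finding its Cantor--Bendixson rank goes back to Grigorchuk \cite{Gri}. The best lower bound known to us is $\omega^{\omega}$, due to Cornulier \cite{Cor}, who used virtually metabelian groups. We obtain the exact value.

\begin{thmE}
Let $m\geq 2$. Every recursive ordinal is the Cantor--Bendixson rank of a finitely presented group in $\mathcal{G}_{m}$. The Cantor--Bendixson rank of $\mathcal{G}_{m}$ is $\omega_{1}^{CK}$, the least non-recursive ordinal.
\end{thmE}

Our main tool is a tensor product $C$ of two Leavitt algebras, which we use in two ways.

1. The elementary group $S$ over $C$ is finitely presented and simple. This lets us turn a finitely presented $C$-module into a finitely presented group with just one more normal subgroup than the module has submodules (section \ref{groups}).

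2. A finite presentation of a $C$-module can describe a machine with two stacks. We give the machine commands for inspecting and erasing its own configuration, and for restarting. Any combination of unfinished computations then generates the whole module, so the machine contributes only one extra submodule (sections \ref{machines} and \ref{prescribed}).

\textbf{Notation:} Modules are right modules, and $g^{h}=h^{-1}gh$. We write $\Omega(\Sigma)$ for the set of positive words on an alphabet $\Sigma$, including the empty word, and $l(w)$ for the length of $w$. We abbreviate `recursively enumerable' to `r.e.', and refer to \cite{Rog} for recursion theory.

\section{Leavitt algebras and group constructions}\label{groups}

We fix two alphabets, with $11$ and $12$ letters:
\[
\Sigma=\{0,1,\ldots,7,\#,\qm,\dg\},\qquad \Sigma'=\{a'\mid a\in\Sigma\}\cup\{\$\}.
\]
Let $\Omega$ be the monoid $\Omega(\Sigma)\times\Omega(\Sigma')$, and $\Lambda$ its monoid algebra over $\F$. Let $\Omega_{k}\subset\Omega$ be the set of pairs in which both words have length $k$.

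\begin{defn}
The \emph{Leavitt algebra} $L(\Sigma)$, or $L_{11}$, is the $\F$-algebra with generators $a,a^{*}$ for $a\in\Sigma$ and relations $a^{*}b=\delta_{ab}$ and $\sum_{a}aa^{*}=1$. We define $L(\Sigma')=L_{12}$ in the same way, and put $C=L(\Sigma)\otimes L(\Sigma')$.
\end{defn}

Thus $C$ is a non-zero finitely presented ring. We extend $*$ to words by $(yz)^{*}=z^{*}y^{*}$. The elements $yz^{*}$ with $y,z\in\Omega$ span $C$, and $\sum_{y\in\Omega_{k}}yy^{*}=1$. Given $c\in C$, all the elements $cy$ with $y\in\Omega_{k}$ lie in the image of $\Lambda$ once $k$ is large.

\begin{lem}\label{extract}
If $0\neq f\in\Lambda$, then $y^{*}fz=1$ in $C$ for some $y,z\in\Omega$. If $f$ involves only one of the alphabets, then $y$ and $z$ may be taken to be words on that alphabet. The ring $C$ is simple, with centre $\F$.
\end{lem}

\begin{proof}
Let $F$ be a non-empty finite set of words on one alphabet, and $w_{0}$ a longest member. Choose a letter $a$ with which $w_{0}$ does not end, and put $z=a^{l(w_{0})}$ and $y=w_{0}z$. Then $y^{*}w_{0}z=1$. For any other $w\in F$, the product $w_{0}^{*}w$ is either $0$ or $v^{*}$ for a non-empty suffix $v$ of $w_{0}$, and $v^{*}z=0$. Applying this to each alphabet in turn proves the first two statements.

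It follows that every non-zero $c\in C$ satisfies $y^{*}cz=1$ for some $y,z\in\Omega$, so $C$ is simple. If $c$ is central then $y^{*}z$ is a unit. Non-empty words and their stars are zero divisors, so $y=z$ and $c=1$.
\end{proof}

The Steinberg group $\St_{n}(C)$ has generators $x_{ij}(r)$, for $i\neq j$ and $r\in C$. They are additive in $r$, the elements $x_{ij}(r)$ and $x_{kl}(s)$ commute if $j\neq k$ and $i\neq l$, and
\begin{equation}\label{steinberg}
x_{ij}(r)x_{jk}(s)=x_{jk}(s)x_{ij}(r)x_{ik}(rs)\qquad(i\neq k).
\end{equation}
For $n\geq3$ this group is perfect. For any ordering of the indices, its upper triangular subgroup embeds in $\GL_{n}(C)$. We need the following results from the literature.

\begin{thm}\label{known}\mbox{}
\\$1$. \textnormal{(\cite{KM})} If $R$ is a finitely presented ring and $n\geq4$, then $\St_{n}(R)$ is finitely presented.
\\$2$. \textnormal{(\cite{Mil} \S5)} If $n\geq5$, then every central extension of $\St_{n}(R)$ splits.
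\\$3$. \textnormal{(\cite{ABC} theorem 7.6)} If $R$ is a regular supercoherent $\F$-algebra, there is an exact sequence
\[
K_{i}(R)\xrightarrow{1-d}K_{i}(R)\to K_{i}(R\otimes L_{d})\to K_{i-1}(R)\xrightarrow{1-d}K_{i-1}(R).
\]
$4$. \textnormal{(\cite{AC} \S6)} The algebras $L_{d}$ are regular supercoherent.
\end{thm}

Taking $R=\F$ in part 3 gives $K_{0}(L_{12})=\mathbb{Z}/11$ and $K_{1}(L_{12})=K_{2}(L_{12})=0$. Taking $R=L_{12}$ and $d=11$ then gives
\[
K_{1}(C)=K_{2}(C)=0.
\]
These are statements about stable groups, and we must transfer them to $\St_{5}(C)$. We do so by arguing with small supports, as is usual for the Brin--Thompson groups \cite{Brin}. Steinberg groups over the single algebra $L_{2}$ have recently been studied by Khanh \cite{Kha}.

Let $\K=\Sigma^{\N}\times(\Sigma')^{\N}$, with the uniform product measure $\mu$. Each $y\in\Omega$ determines a \emph{box}, the set of points beginning with $y$. A clopen set $U$ is a disjoint union of boxes $y_{i}$, and the idempotent $e_{U}=\sum y_{i}y_{i}^{*}$ depends only on $U$. Subdividing a box raises the number of boxes by $10$ or by $11$. So if $U\neq\emptyset$, we can divide $U$ and $\K$ into equally many boxes $y_{i}$ and $z_{i}$. Then $s=\sum y_{i}z_{i}^{*}$ and $s^{*}=\sum z_{i}y_{i}^{*}$ satisfy $s^{*}s=1$ and $ss^{*}=e_{U}$.

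Let $\GL(U)$ be the group of units of $C$ that lie in $1+e_{U}Ce_{U}$. Note that $\GL(U)\cap\GL(V)=\GL(U\cap V)$. A monomial $yz^{*}$ acts on these idempotents by replacing one prefix with another, which changes measure by a fixed factor. Hence:

\begin{quote}
$(*)$ For each $c\in C$ there is a constant $\kappa$ such that, for every clopen $U$, there is a clopen $V$ with $\mu(V)\leq\kappa\mu(U)$, $ce_{U}\in e_{V}C$ and $e_{U}c\in Ce_{V}$.
\end{quote}
In particular, a fixed unit conjugates $\GL(U)$ into some $\GL(V)$ with $\mu(V)$ at most a constant multiple of $\mu(U)$.

Let $\cP=\{U_{1},\ldots,U_{n}\}$ be a partition of a clopen set into non-empty clopen parts. Define $\St(\cP)$ by the Steinberg relations on generators $x_{ij}(r)$ with $r\in e_{U_{i}}Ce_{U_{j}}$. The elements $s$ above identify this group with $\St_{n}(C)$, and its matrix representation with $\pi:x_{ij}(r)\mapsto1+r$.

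If $\cP'$ refines $\cP$, there is a homomorphism $\phi:\St(\cP)\to\St(\cP')$ that splits each generator into the product of its blocks. Indeed, each relation to be checked lies in an upper triangular subgroup. The next lemma is a case of Voronetsky's elimination of roots \cite{Vor}; we include a proof.

\begin{lem}\label{refine}
If $\cP$ has at least five parts, then $\phi$ is an isomorphism.
\end{lem}

\begin{proof}
A generator of $\St(\cP')$ whose two indices lie in different parts of $\cP$ is the image of a generator of $\St(\cP)$. The remaining generators are commutators of these, so $\phi$ is onto.

To each generator $t$ of $\St(\cP')$ we attach an automorphism of $\St(\cP)$. If $t$ is of the first kind, we take conjugation by the corresponding generator of $\St(\cP)$. Otherwise $\pi(t)$ commutes with the idempotents of $\cP$, and we take $x_{ij}(r)\mapsto x_{ij}(\pi(t)^{-1}r\pi(t))$. In both cases the effect on matrices is conjugation by $\pi(t)$.

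A defining relator of $\St(\cP')$ involves at most four parts, so some $U_{k}\in\cP$ meets none of them. The automorphisms attached to its letters preserve the subgroups $\langle x_{kj}(r)\mid j,r\rangle$ and $\langle x_{jk}(r)\mid j,r\rangle$. Since $\pi$ is injective on each of these, the relator acts trivially on both, and together they generate $\St(\cP)$.

So $\St(\cP')$ acts on $\St(\cP)$, with $\phi(g)$ acting as conjugation by $g$. Hence $\ker\phi$ is central. The extension splits by theorem \ref{known}, and $\St(\cP)$ is perfect, so $\ker\phi$ is trivial.
\end{proof}

We may therefore identify the groups $\St(\cP)$, over all partitions of $\K$ into at least five parts, with one group $\Gamma\cong\St_{5}(C)$. For clopen $U$, let $\Gamma(U)$ be the subgroup generated by those generators whose two parts lie in $U$. It is the image of $\St(\cP)$ for any partition $\cP$ of $U$ into at least five parts.

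\begin{lem}\label{local}
If $U\neq\K$, then $\pi$ is injective on $\Gamma(U)$. If $U\subsetneq V$, then $\GL(U)\subseteq\pi(\Gamma(V))$.
\end{lem}

\begin{proof}
We may assume $U\neq\emptyset$. Divide $U$ into five parts and $V\setminus U$ into $n-5$ parts, where $n$ is as large as we please. The resulting map of Steinberg groups is the standard map $\St_{5}(C)\to\St_{n}(C)$. Since $K_{1}(C)=0$, each element of $\GL_{5}(C)$ becomes elementary for large $n$, which proves the second statement. Since $K_{2}(C)=0$, each element of $\St_{5}(C)$ with trivial matrix dies for large $n$. Taking $V=\K$ proves the first.
\end{proof}

\begin{thm}\label{simple}
The map $\pi$ is injective on $\Gamma$. Its image $S$ is a finitely presented simple group which spans $C$.
\end{thm}

\begin{proof}
Fix a point $\xi\in\K$. We claim that for every $g\in\Gamma$ there are clopen sets $U,V$, of arbitrarily small measure, with $\xi\in V$ and $g\in\Gamma(U)\Gamma(\K\setminus V)$.

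First let $g=x_{ij}(r)$ be a generator for a fixed partition into five parts. If $\xi\notin U_{i}\cup U_{j}$ the claim is clear. If $\xi\in U_{j}$, take a small neighbourhood $V\subset U_{j}$ of $\xi$ and write $g=x_{ij}(re_{V})\,x_{ij}(r-re_{V})$. This has the required form by $(*)$. The case $\xi\in U_{i}$ is symmetric.

Now suppose that $t=x_{ij}(r)$ is such a generator and that $g=ab$ is a decomposition as in the claim, with $a\in\Gamma(U)$. By $(*)$ and lemma \ref{local}, there is $a_{1}\in\Gamma(W)$ with $\pi(a_{1})=\pi(tat^{-1})$, where $W$ is small if $U$ is. Both $a_{1}$ and $tat^{-1}$ lie in $\Gamma(U_{i}\cup U_{j}\cup U\cup W)$, and this union is not all of $\K$. So they are equal. Decomposing $t=a_{2}b_{2}$ gives $tg=(a_{1}a_{2})(b_{2}b)$. The generators are involutions, so the claim follows by induction.

Suppose $\pi(g)=1$, and write $g=ab$ as in the claim. Then $\pi(b)=\pi(a)^{-1}$ lies in $\GL(U\setminus V)$. Choose a small $W$ with $U\setminus V\subsetneq W\subseteq\K\setminus V$. Some element of $\Gamma(W)$ has the same matrix as $b$, and it equals $b$ because both lie in $\Gamma(\K\setminus V)$. Thus $g\in\Gamma(U\cup W)$, and $g=1$ by lemma \ref{local}. So $S\cong\St_{5}(C)$, which is finitely presented. The span of $S$ is a subring containing $e_{U_{i}}Ce_{U_{j}}$ for all $i\neq j$, so it is $C$.

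Finally, let $H$ be normal in $S$ and $1\neq h\in H$. By lemma \ref{extract}, $h$ is not central in $C$. So for every partition, however fine, some generator fails to commute with $h$. By $(*)$, taking a commutator gives an element $1\neq g\in H\cap\GL(U_{1})$ with $U_{1}\neq\K$. Extend $U_{1}$ to a partition into five parts. Then $H$ contains $(1+r)(1+r)^{g}=1+(1+g^{-1})r$ for all $r\in e_{U_{1}}Ce_{U_{2}}$, and one of these is non-trivial. As $C$ is simple, relation \eqref{steinberg} shows that $H$ contains every generator.
\end{proof}

We now pass from modules to groups. The calculation below is in the style of \cite{KM}.

\begin{thm}\label{affine}
The group $C\rtimes S$, with $S$ acting by right multiplication, is finitely presented. For any $C$-module $B$, the proper normal subgroups of $G=B\rtimes S$ are exactly the submodules of $B$. Every normal subgroup $H$ of $G$ satisfies $[H,G]=H$.
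\end{thm}

\begin{proof}
A partition into five parts identifies $C\rtimes S$ with $C^{5}\rtimes\St_{5}(C)$, where $C^{5}$ consists of row vectors. Adjoin generators $y_{1},\ldots,y_{5}$ to $\St_{5}(C)$, subject to
\[
y_{i}^{2}=[y_{i},y_{j}]=1,\qquad y_{i}^{x_{ij}(1)}=y_{i}y_{j},\qquad [y_{i},x_{jk}(s)]=1\quad(j\neq i),
\]
where $s$ runs through a finite generating set of $C$ containing $1$. The resulting group is finitely presented and maps onto $C^{5}\rtimes\St_{5}(C)$. We construct an inverse map. By \eqref{steinberg}, the last relation holds for all $s\in C$.

For $i\neq j$ put $y_{j}^{(i)}(r)=y_{i}\,y_{i}^{x_{ij}(r)}$. This commutes with $y_{k}$ for all $k\neq i$. For distinct $i,j,k$, conjugating $y_{i}$ by both sides of $x_{ik}(1)x_{kj}(r)=x_{kj}(r)x_{ik}(1)x_{ij}(r)$ gives
\[
y_{i}\,y_{k}\,y_{j}^{(k)}(r)=y_{i}\,y_{j}^{(i)}(r)\,y_{k}.
\]
So $y_{j}^{(i)}(r)$ does not depend on $i$. Call it $y_{j}(r)$, and note that $y_{j}(1)=y_{j}$.

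By choosing $i$ different from all other indices in sight, we see that $y_{j}(r)$ commutes with every $y_{k}$, and with every $x_{kl}(s)$ for which $k\neq j$. It therefore commutes with every $y_{l}(s)$. Conjugating $y_{i}$ by $x_{ij}(r)x_{ij}(s)$ shows that $y_{j}(r)$ is additive in $r$. Conjugating $y_{i}$ by both sides of \eqref{steinberg} gives $y_{j}(r)^{x_{jk}(s)}=y_{j}(r)y_{k}(rs)$. These relations define the required inverse.

Since $S$ spans $C$, the normal subgroups of $G$ inside $B$ are the submodules. The elements $s-1$ with $s\in S$ span a non-zero ideal, which must be $C$. So $[H,S]=H$ for every submodule $H$, and $G$ is perfect. A normal subgroup $H$ not inside $B$ maps onto $S$. It then contains $[B,H]=[B,S]=B$, so $H=G$.
\end{proof}

\section{Machines and modules}\label{machines}

Our $C$-modules will be induced from $\Lambda$-modules. For a single Leavitt algebra this construction is studied in \cite{AB}. We need only the following.

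\begin{lem}\label{induce}
Let $M$ be a $\Lambda$-module.
\\$1$. For each $b\in M\otimes_{\Lambda}C$ there is $k$ such that $by\in M\otimes1$ for all $y\in\Omega_{k}$. Moreover $b=\sum_{y\in\Omega_{k}}(by)y^{*}$.
\\$2$. If $m\otimes1=0$, then there is $k$ such that $my=0$ for all $y\in\Omega_{k}$.
\end{lem}

\begin{proof}
Part 1 follows from the corresponding facts in $C$. For part 2, consider functions $f(u,v)$ with values in $M$, defined when $u\in\Omega(\Sigma)$ and $v\in\Omega(\Sigma')$ are both sufficiently long. Identify two functions if they agree on all sufficiently long pairs. The formulae
\[
(fa)(u,v)=f(au,v),\qquad (fa^{*})(bu,v)=\delta_{ab}f(u,v)\qquad(a,b\in\Sigma),
\]
and their analogues for $\Sigma'$, make these functions into a $C$-module. The map sending $m$ to the function $(u,v)\mapsto muv$ is $\Lambda$-linear, so it factors through $M\otimes_{\Lambda}C$.
\end{proof}

Fix a recursively presented module $N$, with generators $n_{0},\ldots,n_{k}$. We first convert it to a cyclic $\Lambda$-module. Let $N^{\flat}=\bigoplus_{i\in\N}N$, and write $(n,i)$ for the element $n$ of the $i^{th}$ summand. The letters $0,1,2$ of $\Sigma$ act by
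\[
(n,i)\cdot0=(n,i+1),\qquad (n,i)\cdot1=(n,i-1),\qquad (n,i)\cdot2=(nt_{i},0),
\]
where $(n,-1)$ means zero. All other letters of both alphabets act as the identity.

The first two operators generate the projection onto each summand, and the identifications between summands. So the submodules of $N^{\flat}$ are exactly the sums $\bigoplus_{i}N'$ with $N'$ a submodule of $N$. In particular $\sum_{i}(n_{i},i)$ generates $N^{\flat}$. Its annihilator $J$ in the free algebra $\F\langle\Sigma\rangle$ is a right ideal which is r.e., uniformly in the presentation of $N$.

\begin{defn}
A \emph{machine} has two disjoint finite sets of \emph{states}, $Q$ and $Q'$. A \emph{configuration} is an element $quv$ of the free $\Lambda$-module on the states, where $q$ is a state, $u\in\Omega(\Sigma)$ is the \emph{first word}, and $v\in\Omega(\Sigma')$ is the \emph{second word}. States in $Q$ \emph{read} the first word, and states in $Q'$ read the second. For each state $q$ and each letter $a$ of the alphabet it reads, there is one \emph{rule}, which replaces $qa$ by a finite sum of configurations. Any rule that we do not specify has right side zero.

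A configuration is \emph{waiting} if the word read by its state is empty. To every other configuration exactly one rule applies: it removes the initial letter of that word, and may \emph{write} letters at the front of both words. A \emph{run} is a sequence of configurations, each a summand of the result of applying a rule to the one before. The \emph{module of the machine} is the $\Lambda$-module generated by the states, with the rules as relations.
\end{defn}

\begin{lem}\label{basis}
If a machine has no infinite run, then the waiting configurations form an $\F$-basis of its module.
\end{lem}

\begin{proof}
By K\"onig's lemma, repeated application of the rules reduces each configuration to a finite sum of waiting ones. This defines a linear map that fixes the waiting configurations and preserves classes in the module. It kills the submodule of relations, which is spanned by the differences between a non-waiting configuration and the result of applying its rule.
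\end{proof}

Our machine has a state $x\in Q'$, with rules $xb\to x$ for all $b\in\Sigma'$. It will represent the generator of $N^{\flat}$. The next lemma is routine programming. The one point requiring care is that the machine must stop from every configuration, including meaningless ones.

\begin{lem}\label{program}
From an enumeration of $J$ we can recursively construct a machine, consisting of $x$ and some \emph{computing states}, with the following properties.
\\$1$. It has no infinite run.
\\$2$. A computing state has a non-zero rule only for digits, $\#$, and their primed versions. Only primed digits and $\#'$ are written on the second word.
\\$3$. There is a computing state $s$ such that $s\,1^{n}\#\,\#'$ reduces to $xr_{n}$ for all $n\geq0$, where $\{r_{0},r_{1},\ldots\}=J$.
\end{lem}

\begin{proof}
Encode a sum of words $w_{1}+\cdots+w_{j}$ by writing each $w_{i}$ backwards, preceded by a plus sign, ending with a full stop, and translating into a binary block code. Take a Turing machine with a one-way binary tape which, started on a blank tape, runs forever and uses at most $n$ cells in its first $n\geq1$ steps. We arrange that whenever it is in a certain state, the used part of its tape begins with the code of an element of $J$, and that every element of $J$ is displayed in this way. Let $r_{n}$ be the element displayed after $n$ steps, or zero if there is none; take $r_{0}=0$.

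Regard the digits before $\#$ and $\#'$ in a configuration as the two halves of a tape. A \emph{sweep} repeatedly reads a digit from one word and writes a digit on the other. On reading the end marker it writes the marker back, and passes to a state that reads the other word. A digit holds three bits. We use them for the content of a cell, the presence of the head, and a tick.

Starting from $s$, a fixed number of sweeps turn $1^{n}$ into $n$ blank unticked cells, with the head on the first. After that, each pair of sweeps ticks one more cell and carries out one step of the Turing machine, whose state is recorded in ours. Ticks are never removed.

When no unticked cell remains, the result is zero unless an element is displayed. If one is, we move the tape to the second word, with the first cell in front, and remove $\#$. We then decode the second word, using states of two kinds. A \emph{skipping} state ignores letters of $\Sigma$, becomes zero at a full stop, and at a plus sign becomes the sum of a skipping state and a copying state. A \emph{copying} state writes each decoded letter on the first word, and becomes $x$ at a plus sign or full stop. Starting in a skipping state, we obtain $xr_{n}$.

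Now consider a run from an arbitrary configuration. Each sweep is finite and preserves the number of cells. There are boundedly many initial sweeps, and each later complete pair ticks a cell or ends the simulation. The decoding states and $x$ only shorten the second word. So the run is finite.
\end{proof}

\begin{defn}\label{full}
We enlarge this machine as follows.

\emph{The counter.} Add states $z,p_{2}\in Q'$ and $p_{1}\in Q$, with rules
\begin{align*}
z\,0'&\to s\,\#', & p_{1}\,1&\to p_{1}\,1', & p_{2}\,1'&\to p_{2}\,1,\\
z\,1'&\to p_{1}\,1\,\#', & p_{1}\,\#&\to p_{2}\,\#, & p_{2}\,\#'&\to z.
\end{align*}

\emph{The first tester.} Add to $Q'$ an \emph{eraser} $e_{b}$ for each $b\in\Sigma'$, and a state $g_{q}$ for each $q$ which is $x$, a computing state or a counter state. List these new states as $h_{1},\ldots,h_{j}$. Add states $d_{0},\ldots,d_{j}$ to $Q$, and the rules
\[
d_{i-1}\,1\to d_{i},\quad d_{i}\,0\to h_{i}\quad(1\leq i\leq j),\qquad d_{0}\,\#\to d_{0},\qquad e_{b}\,b\to d_{0},\qquad g_{q}\,\$\to q.
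\]

\emph{The second tester.} Add to $Q$ an eraser $\bar e_{a}$ for each $a\in\Sigma$, and one more state $\bar g$. List these as $\bar h_{1},\ldots,\bar h_{12}$. Add states $\bar d_{0},\ldots,\bar d_{12}$ to $Q'$, and the rules
\[
\bar d_{i-1}\,1'\to\bar d_{i},\quad \bar d_{i}\,0'\to\bar h_{i}\quad(1\leq i\leq12),\qquad \bar d_{0}\,\#'\to\bar d_{0},\qquad \bar e_{a}\,a\to\bar d_{0}.
\]

\emph{The queries.} Call a state \emph{visible} if it is not $x$, $z$ or an eraser. Give the visible states distinct names $c(q)\in\Omega(\{0,1\})$, all of the same length, and write $c(q)'$ for the primed copy of $c(q)$. For visible $q$, use the rules
\[
q\,\qm\to d_{0}\,c(q)'\quad(q\in Q),\qquad q\,\qm'\to\bar d_{0}\,c(q)\quad(q\in Q').
\]
\end{defn}

Two properties of the testers can be read off from the rules, and we use them repeatedly.

\begin{quote}
(A) A run starting in state $d_{0}$, with no $\qm'$ or $\$$ in its second word, stays in the first tester. It writes only $0'$ and $1'$. It reads at least two letters of the first word before each visit to a state in $Q'$.

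(B) A run starting in state $\bar d_{0}$, with no $\qm$ in its first word, stays in the second tester. It writes only $0$ and $1$. It reads at least two letters of the second word before each visit to a state in $Q$.
\end{quote}

\begin{lem}\label{stops}
The enlarged machine has no infinite run.
\end{lem}

\begin{proof}
The letters $\qm'$ and $\$$ are never written, so we may pass to a tail of the run in which neither is read. If this tail enters the first tester then it stays there, and shortens the first word at least every second step. While in the second tester it shortens the second word in the same way, and it can leave only for the first tester. So an infinite run eventually avoids both testers.

It then cannot enter a computing state or $x$, by lemma \ref{program}. So it remains in the counter. But the loops at $p_{1}$ and $p_{2}$ are finite, and the second word is shortened between consecutive visits to $z$.
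\end{proof}

Let $M_{0}$ be the module of the enlarged machine. We impose one further relation, and define
\[
M=M_{0}/(z\#)\Lambda .
\]

\begin{lem}\label{structure}
The submodule $x\Lambda$ of $M$ is isomorphic to $N^{\flat}$. The quotient $M/x\Lambda$ has a basis consisting of the waiting configurations other than those of the forms $xu$ and $z\,1^{n}\#u$. The configurations $z\,1^{n}\#u$ vanish in $M$.
\end{lem}

\begin{proof}
In $M_{0}$ we have $(z\,1^{n}\#)1'=z\,1^{n+1}\#$ and $(z\,1^{n}\#)0'=xr_{n}$, while the other letters of $\Sigma'$ annihilate $z\,1^{n}\#$. Hence $(z\#)\Lambda$ is spanned by $xJ$ and the waiting configurations $z\,1^{n}\#u$, for $n\geq0$ and $u\in\Omega(\Sigma)$. Now apply lemmas \ref{basis} and \ref{stops}.
\end{proof}

\section{Finding groups with prescribed normal subgroups}\label{prescribed}

Put $B=M\otimes_{\Lambda}C$ and $B_{0}=xC$. Then $B$ is a finitely presented $C$-module, and its presentation is computable from that of $N$. We determine all of its submodules, beginning with the effect of the erasers.

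\begin{lem}\label{generate}
Each element $d_{0}f$ with $0\neq f\in\F\langle\Sigma'\rangle$ generates $B$. So does each element $\bar d_{0}f$ with $0\neq f\in\F\langle\Sigma\rangle$.
\end{lem}

\begin{proof}
In $B$ we have $e_{b}=\sum_{c\in\Sigma'}(e_{b}c)c^{*}=d_{0}b^{*}$. Also $e_{b}=d_{0}u$ for a word $u=1^{i}0$, which commutes with $L(\Sigma')$. Thus $(d_{0}f)u=d_{0}b^{*}f$ for all $f\in L(\Sigma')$. Repeating this and using lemma \ref{extract}, we see that the submodule generated by $d_{0}f$ contains $d_{0}$. Likewise the submodule generated by $\bar d_{0}f$ contains $\bar d_{0}$.

Now $d_{0}C$ contains the states of the first tester, and hence $x$ and all computing and counter states. It contains $g_{x}\qm'=\bar d_{0}c(g_{x})$, hence $\bar d_{0}$, hence the whole second tester. So $d_{0}C=B$. Finally $\bar d_{0}C$ contains $\bar g\,\qm=d_{0}c(\bar g)'$, so it too equals $B$.
\end{proof}

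Each element of $M_{0}$ is uniquely a sum of distinct waiting configurations, which we call its \emph{terms}.

\begin{lem}\label{visible}
If $m\in M_{0}$ has a term with a visible state, then the image of $m$ generates $B$.
\end{lem}

\begin{proof}
Suppose first that the visible state lies in $Q$. We calculate modulo $x\Lambda$.

Multiply $m$ by $(\dg')^{k}$, where $k$ exceeds the length of every word in $m$ by at least two. A term $qv$ with $q\in Q$ becomes the waiting configuration $qv(\dg')^{k}$. A term with state in $Q'$ becomes zero, unless it has the form $e_{\dg'}u$. In that case it becomes $d_{0}u(\dg')^{k-1}$, and by (A) the ensuing run cannot exhaust the second word. So the result is zero, or a waiting configuration with some state $d_{i}$ and fewer than $k$ letters $\dg'$. This cannot cancel a term $qv(\dg')^{k}$.

We now have an element $m_{1}$ all of whose terms have states in $Q$. At least one of these states is visible, and every term whose state is an eraser has second word ending in $\dg'$.

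Multiply $m_{1}$ by $\qm\,\#^{l}$, where $l$ exceeds the length of every word in $m_{1}$. The terms $qv$ with $q$ visible become $d_{0}c(q)'v$, and these are distinct. A term $\bar e_{a}v$ becomes zero unless $a=\qm$, in which case it becomes $\bar d_{0}\#^{l}v$. By (B) the ensuing run stays in the second tester and cannot exhaust the first word. Nor can it exhaust the second, because each $\bar d_{i}$ becomes zero on reading the final letter $\dg'$. So this term also becomes zero.

Hence $m\Lambda$ contains an element $d_{0}f+n$, with $0\neq f\in\F\langle\Sigma'\rangle$ and $n\in x\Lambda$. The letters $\qm'$ and $\dg'$ both act as the identity on $N^{\flat}$. So in $M$, multiplying by $\qm'+\dg'$ leaves $d_{0}f(\qm'+\dg')$, and lemma \ref{generate} applies.

If the visible state lies in $Q'$, exchange the roles of the two words and the two testers. That is, multiply in turn by $\dg^{k}$, by $\qm'(\#')^{l}$ and by $\qm+\dg$. The only difference is that terms with state $z$ survive the first multiplication. They become zero at the second.
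\end{proof}

\begin{lem}\label{lattice}
We have $B_{0}\neq B$, and every proper submodule of $B$ lies in $B_{0}$. The map $N'\mapsto N'C$ is an isomorphism from the lattice of $\Lambda$-submodules of $N^{\flat}$ to the lattice of submodules of $B_{0}$. Its inverse takes preimages in $N^{\flat}$.
\end{lem}

\begin{proof}
Let $N'$ be a submodule of $N^{\flat}$. Then $B/N'C=(M/N')\otimes_{\Lambda}C$. By lemma \ref{induce}, if the image of $m\in M$ lies in $N'C$, then $m\,\qm^{k}(\qm')^{k}\in N'$ for some $k$. For $m\in N^{\flat}$ this says that $m\in N'$. So $N'$ is the preimage of $N'C$. Every submodule of $B_{0}$ is generated by its preimage in $N^{\flat}$, by part 1 of the same lemma. This gives the isomorphism.

The element $d_{0}\qm^{k}(\qm')^{k}=d_{0}(c(d_{0})')^{k}(\qm')^{k}$ never lies in $N^{\flat}$, by lemma \ref{structure}. So $d_{0}\notin B_{0}$.

Now suppose that $H$ is a proper submodule of $B$ not contained in $B_{0}$. Let $\mathcal{X}$ be the set of $m\in M_{0}$ whose image lies in $H\setminus B_{0}$. It is non-empty by lemma \ref{induce}. No member of $\mathcal{X}$ has a visible term, by lemma \ref{visible}. Since $\sum_{y\in\Omega_{1}}yy^{*}=1$, for every $m\in\mathcal{X}$ there are letters $a\in\Sigma$ and $b\in\Sigma'$ with $mab\in\mathcal{X}$. Consider the effect of multiplication by $ab$ on each kind of term.

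A term $zu$ becomes zero unless $b$ is $0'$ or $1'$. In these cases the second word never contains $\$$, so the run can return to $z$ only through $p_{1}$ and $p_{2}$. It then ends at a configuration $z\,1^{n}\#u_{1}$, which vanishes in $B$.

A term $e_{c}u$ becomes zero or $d_{0}ua$. By (A), the run from there stays in the first tester, and if it ends at an eraser then the remaining word is shorter than $u$. By (B), the corresponding statement holds for a term $\bar e_{c}v$. Terms with state $x$ remain in $x\Lambda$.

So after one multiplication, and after discarding terms that vanish in $B$, we have a member of $\mathcal{X}$ whose states are all erasers or $x$. Each further multiplication within $\mathcal{X}$ preserves this property, and reduces the greatest length of a word in an eraser term. We eventually reach a member of $\mathcal{X}$ lying in $x\Lambda$, which is absurd.
\end{proof}

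We can now prove the full form of our main result.

\begin{thm}\label{main}
There are a finite presentation $\langle X|R\rangle$ and a recursive procedure that, given a recursively presented module $N$, outputs a word $\rho$ on $X$ such that the group $G_{N}=\langle X|R,\rho\rangle$ has the following properties.
\\$1$. There are normal subgroups $B_{0}<B<G_{N}$, with $B$ an elementary abelian $2$-group and $G_{N}/B\cong S$. Every normal subgroup other than $B$ and $G_{N}$ lies in $B_{0}$.
\\$2$. There is an additive embedding $\iota:N\to B_{0}$, uniformly computable on representatives, such that $H\mapsto\iota^{-1}(H)$ is an isomorphism from the lattice of normal subgroups of $G_{N}$ lying in $B_{0}$ to the lattice of submodules of $N$.
\\$3$. Every normal subgroup $H$ satisfies $[H,G_{N}]=H$.
\end{thm}

\begin{proof}
Let $G_{N}=B\rtimes S$, and let $\iota(n)$ be the image of $(n,0)\in N^{\flat}$. Apart from computability, the three properties follow from theorem \ref{affine} and lemma \ref{lattice}.

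Let $\langle X|R\rangle$ present $C\rtimes S$. By lemma \ref{generate}, each state can be written in $B$ as $d_{0}c$ with $c\in C$, and we can find such expressions by search. Substituting them in the relations gives $B=C/(c_{1}C+\cdots+c_{k}C)$, with the $c_{i}$ computed. If $y_{1},\ldots,y_{k}$ are disjoint boxes, this right ideal is generated by $\rho=\sum c_{i}y_{i}^{*}$. It is therefore the normal closure of $\rho$ in $C\rtimes S$.

Elements of $C$ are effectively expressed as words on $X$ by the formulae in the proof of theorem \ref{affine}. Finally, equality in $N^{\flat}$ is r.e., so we can find by search an expression for $(n,0)$ as a multiple of $x$. Thus $\iota$ is computable.
\end{proof}

The following special case suffices for most of our applications. A \emph{down-set} of a preorder $\preceq$ is a set which contains $j$ whenever it contains some $i\succeq j$.

\begin{cor}\label{order}
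Given an r.e.\ preorder $\preceq$ on $\N$ and an r.e.\ down-set $Z$, we can recursively construct a finite presentation of a group $G$, and words $w_{0},w_{1},\ldots$, such that $w_{i}=1$ in $G$ if and only if $i\in Z$. The lattice of normal subgroups of $G$ is the lattice of down-sets containing $Z$, with a chain of three elements added on top.
\end{cor}

\begin{proof}
Adjoin a new greatest element $\infty$ to $\N$, and take a vector space with basis $v_{i}$, for $i\in\N\cup\{\infty\}$. Enumerate the pairs $j\preceq i$. If this is the $k^{th}$ pair, let $t_{k}$ send $v_{i}$ to $v_{j}$ and kill the other basis vectors. The pairs $i\preceq i$ give the coordinate projections, so the submodules are exactly the spans of down-sets.

Let $N$ be the quotient by the span of $Z$. It is generated by $v_{\infty}$, whose annihilator is r.e. Take $G=G_{N}$ and $w_{i}=\iota(v_{i})$.
\end{proof}

\section{Finding non-trivial elements of normal subgroups}

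The word problem is uniformly solvable for finitely presented simple groups, because the whole generating set can take the place of the element $s$ in Kuznetsov's argument. We show that there is no such substitute for monolithic groups.

\begin{thm}\label{monolith}
No algorithm, given a finite presentation of a monolithic group, outputs a non-trivial element of the monolith. This holds even for groups with at most four normal subgroups, and the word problem is not uniformly solvable for these groups.
\end{thm}

\begin{proof}
Let $W$ be an r.e.\ set which is not recursive. For $n\in\N$, let $N_{n}$ have one generator $v$, the relations $vt_{i}=0$ for all $i$, and also the relation $v=0$ if $n\in W$. By theorem \ref{main}, the normal subgroups of $G_{N_{n}}$ form a chain with three or four members. The word $\iota(v)$ is trivial exactly when $n\in W$. So there is no uniform solution to the word problem for these groups.

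An algorithm producing a non-trivial element $s$ of the monolith would give such a solution. For any word $w$, either $w=1$, or $s$ lies in the normal closure of $w$. These alternatives are exclusive, and both are r.e.
\end{proof}

Each group in this proof has solvable word problem. We now place the difficulty inside a single group, using Dekker's deficiency sets (see \cite{Rog}).

\begin{thm}\label{chain}
There is a finitely presented group with unsolvable word problem whose non-trivial normal subgroups form a single descending sequence. All of its proper quotients have solvable word problem.
\end{thm}

\begin{proof}
Let $f$ be an injective recursive function with non-recursive range, and put
\[
Z=\{i\mid f(k)<f(i)\textnormal{ for some }k>i\}.
\]
This set is r.e., and its complement is infinite. It is not recursive. Otherwise, given $n$, we could find $i\notin Z$ with $f(i)>n$, and then $n$ would be in the range of $f$ just when it is among $f(0),\ldots,f(i)$.

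Declare $j\preceq i$ if either $j\in Z$, or $i\leq j$ and $f(i)\leq f(k)$ for all $k$ with $i\leq k\leq j$. This relation is r.e. Suppose that the second alternative holds and $i\in Z$. Then $f(k)<f(i)\leq f(j)$ for some $k>j$, so $j\in Z$. Thus $Z$ is closed downwards. For $i,j\notin Z$ we have $j\preceq i$ exactly when $i\leq j$. Hence $\preceq$ is a preorder.

The down-sets properly containing $Z$ are the sets $Z\cup\{j\mid j\geq i\}$ with $i\notin Z$, and these form a descending sequence. Corollary \ref{order} gives a group with the required normal subgroups, and its word problem is unsolvable because $Z$ is not recursive. The group satisfies the maximal condition on normal subgroups, so its quotients are finitely presented. Each proper quotient is trivial or monolithic, and so has solvable word problem.
\end{proof}

\section{Applications}

We first determine the complexity of the two chain conditions.

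\begin{thm}\label{maxn}
The set of finite presentations of groups satisfying the maximal condition on normal subgroups is $\Pi^{1}_{1}$-complete. The same is true for the minimal condition.
\end{thm}

\begin{proof}
It is an arithmetical condition on a sequence of sets of words that it forms a strictly ascending, or strictly descending, chain of normal subgroups. So both properties are $\Pi^{1}_{1}$.

There is a uniformly recursive sequence of linear orders $\leq_{n}$ on $\N$ for which the set of $n$ with $\leq_{n}$ a well-order is $\Pi^{1}_{1}$-complete (\cite{Rog} chapter 16). Apply corollary \ref{order} to $\leq_{n}$, with $Z=\emptyset$. The resulting group satisfies the minimal condition if and only if $\leq_{n}$ is a well-order. Using the reverse of $\leq_{n}$ gives the same reduction for the maximal condition.
\end{proof}

We turn to the space $\mathcal{G}_{m}$ of marked groups. This is the set of normal subgroups of the free group $F_{m}$, with the topology induced from $2^{F_{m}}$. The Cantor--Bendixson derivatives of a space are formed by repeatedly deleting the isolated points, taking intersections at limit ordinals. A point has \emph{rank} $\alpha$ if it is isolated in the $\alpha^{th}$ derivative. The \emph{rank of the space} is the first ordinal at which the process stabilises.

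If $G\in\mathcal{G}_{m}$ is finitely presented, then its quotients form an open subset of $\mathcal{G}_{m}$. So the rank of $G$ equals the rank of the trivial subgroup in the space of normal subgroups of $G$ (see \cite{CGP}, \cite{Cor}). To work with two generators we use a device of B.~H. and H.~Neumann \cite{NN}.

\begin{lem}\label{twogen}
Let $G=G_{N}$. For every sufficiently large prime $p$, the finitely presented group $G\wr C_{p}$ is generated by two elements. Its proper normal subgroups are the direct powers $H^{p}$, with $H$ normal in $G$.
\end{lem}

\begin{proof}
Let $g_{1},\ldots,g_{r}$ generate $G$, and let $p>2^{r+1}$. Let $f\in G^{p}$ have entry $g_{i}$ in position $2^{i}$, and trivial entries elsewhere. For $i\neq j$, the two shifts of $f$ that have $g_{i}$ and $g_{j}$ in position $0$ have no other position in common in their supports. So $\langle f,C_{p}\rangle$ contains the element with entry $[g_{i},g_{j}]$ in position $0$ and trivial entries elsewhere. Conjugating by shifts of $f$, we obtain all of $[G,G]=G$ in position $0$. Hence $\langle f,C_{p}\rangle=G\wr C_{p}$.

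By part 3 of theorem \ref{main}, a normal subgroup of $G^{p}$ is the product of its projections. If it is invariant under $C_{p}$, these projections are equal. If a normal subgroup of $G\wr C_{p}$ is not contained in $G^{p}$, then its commutators with one factor project onto that factor. So it contains $G^{p}$, and is the whole group.
\end{proof}

\begin{thm}\label{CB}
Let $m\geq 2$. Every recursive ordinal is the Cantor--Bendixson rank of a finitely presented group in $\mathcal{G}_{m}$. The Cantor--Bendixson rank of $\mathcal{G}_{m}$ is $\omega_{1}^{CK}$, the least non-recursive ordinal.
\end{thm}

\begin{proof}
The trivial group has rank $0$. Let $\alpha\geq1$ be recursive, and take a recursive well-order on $\N$ of type $\omega^{\alpha}$. Apply corollary \ref{order} to its reverse, with $Z=\emptyset$, and then apply lemma \ref{twogen}. We obtain a finitely presented group $G\in\mathcal{G}_{m}$ whose normal subgroups, ordered by reverse inclusion, have order type $4+\omega^{\alpha}+1=\omega^{\alpha}+1$.

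The space of normal subgroups of $G$ is compact. The subgroups containing a given one form a closed set, as do those contained in it. So the topology is at least as fine as the order topology, which is Hausdorff, and the two therefore agree. The trivial subgroup is the point $\omega^{\alpha}$ of this ordinal space, and has rank $\alpha$.

Thus the rank of $\mathcal{G}_{m}$ is at least $\omega_{1}^{CK}$. On the other hand, $\mathcal{G}_{m}$ is an effectively closed ($\Pi^{0}_{1}$) subset of Cantor space. By a theorem of Kreisel \cite{Kre}, every such set has rank at most $\omega_{1}^{CK}$.
\end{proof}

\end{document}
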